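\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question*}{Question}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ord}{ord}
\renewcommand{\AA}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\OO}{\mathcal O}
\newcommand{\NNN}{\mathcal N}
\newcommand{\PPP}{\mathcal P}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

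\title[A finitely generated group that determines the affine space]
{A finitely generated group that determines the affine space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $n\geq 3$ let $\Gamma_n$ be the group of polynomial automorphisms of $\AA^n$ generated by $\SL_n(\ZZ)$, the integral translations and one quadratic shear. We prove that a normal irreducible complex variety, of any dimension, admits a faithful action of the abstract group $\Gamma_n$ if and only if it is a product $\AA^n\times Z$. The same holds birationally, and for subgroups of finite index. In particular, $\AA^n$ is the only connected variety of dimension at most $n$ on which $\Gamma_n$ acts faithfully.

This follows from a superrigidity theorem with non-linear targets. In any birational action of $\Gamma_n$, either all shears have finite order, or the variety maps equivariantly and dominantly to a symmetric power of $\AA^n$. The proof is arithmetic and rests on the Hodge index theorem in Arakelov geometry.
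\end{abstract}

\maketitle

\section{Introduction}

How many of its symmetries are needed to recognize the affine space? Unless stated otherwise, varieties are defined over $\CC$. Kraft \cite{Kr17} showed that $\AA^n$ is determined among connected affine varieties by the ind-group $\Aut(\AA^n)$. Kraft, Regeta and van Santen \cite{KRvS21} asked whether the abstract group suffices. They proved that it does for quasi-affine toric varieties of dimension $\geq n$, and for smooth irreducible quasi-projective varieties of dimension $\leq n$ with finite Picard group and non-zero Euler characteristic. Cantat, Regeta and Xie \cite{CRX23} settled the case of all connected affine varieties. On the birational side, the group $\Bir(X)$ detects rationality \cite{Ca14,RUvS24}, and it determines every ruled variety up to birational maps and field automorphisms \cite{CERUvS25}.

All these theorems concern uncountable groups, and for abstract groups it is uncountability that produces algebraic families of transformations. In the theory of linear groups, Margulis superrigidity shows that a finitely generated lattice already remembers the ambient group. This suggests the following.

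\begin{question*}
Is the affine space determined by a finitely generated group of its automorphisms? On which varieties can such a group act?
\end{question*}

Cantat and Xie \cite{CX18} proved that a subgroup of finite index in $\SL_n(\ZZ)$, $n\geq3$, embeds in $\Bir(X)$ only if $\dim X\geq n-1$, and that $X$ is rational in the case of equality. In higher dimension such groups do not identify the variety. Even $\SL_n(\ZZ)\ltimes\ZZ^n$ acts faithfully on $(\CC^*)^n$ and on the $n$-th power of an elliptic curve. We show that one more generator removes this freedom in all dimensions. \emph{Throughout, $n\geq 3$}, and
\[
\Gamma_n:=\langle\, \SL_n(\ZZ)\ltimes\ZZ^n,\ \psi\,\rangle\subset\Aut(\AA^n),
\qquad \psi(x):=(x_1+x_2^2,x_2,\ldots,x_n).
\]

\begin{maintheorem*}
Let $\Gamma\subseteq\Gamma_n$ be a subgroup of finite index, and let $X$ be a variety.
\begin{enumerate}
\item If $X$ is irreducible, then $\Gamma$ embeds in $\Bir(X)$ if and only if $X$ is birational to $\AA^n\times Z$ for some variety $Z$.
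\item If $X$ is irreducible and normal, then $\Gamma$ embeds in $\Aut(X)$ if and only if $X\simeq\AA^n\times Z$ for some variety $Z$.
\item If $X$ is connected and $\dim X\leq n$, then every embedding $\Gamma\hookrightarrow\Aut(X)$ is induced by an isomorphism $\AA^n\simeq X$.
\end{enumerate}
\end{maintheorem*}

Embeddings are injective homomorphisms of abstract groups. The variety $X$ need not be affine or quasi-projective, and in (1) and (2) its dimension is arbitrary. The conclusions on the shape of $X$ hold a fortiori when $\Aut(X)$, respectively $\Bir(X)$, contains the polynomial automorphism group in $n$ variables over some ring $R\supseteq\ZZ$. Part (3) with $X=\AA^n$ says that every embedding $\Gamma\hookrightarrow\Aut(\AA^n)$ is a conjugation.

The Main Theorem comes from a description of the actions themselves. A \emph{shear} is an automorphism $x\mapsto x+P(x)v$ with $v\in\QQ^n$, $P\in\QQ[x_1,\ldots,x_n]$ and $\partial_vP=0$.

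\begin{theorem}\label{thm:super}
Let $\Gamma\subseteq\Gamma_n$ be of finite index, let $X$ be an irreducible variety, and let $\rho\colon\Gamma\to\Bir(X)$ be a homomorphism. Then exactly one of the following holds.
\begin{enumerate}
\item Every shear in $\Gamma$ is mapped to an element of finite order.
\item The homomorphism $\rho$ is injective, and for some $k\geq1$ there is a dominant $\Gamma$-equivariant rational map $\pi\colon X\dashrightarrow\Sym^k\AA^n$.
\end{enumerate}
In case $(2)$, if $X$ is normal and $\rho(\Gamma)\subseteq\Aut(X)$, then $\pi$ can be taken to be a morphism.
\end{theorem}

Examples for (2) are the powers of $\AA^n$ and their tensor and jet bundles. The conclusion resembles the theorem of Chen and Mann \cite{CM23} that orbits of full homeomorphism groups are covers of configuration spaces. In dimension $\leq 2n-2$ we deduce that every faithful action splits off the standard one (Corollary~\ref{cor:small}). Case (1) includes the actions through finite quotients. We do not classify the actions in that case, and our method does not cover $n=2$.

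To prove Theorem~\ref{thm:super} we attach to each shear a rational vector field on $X$. At a general point of $X$ these fields depend only on the jets of $P$ at finitely many points of $\AA^n$, and this defines $\pi$. The main difficulty is the existence of the vector fields.

\begin{theorem}\label{thm:unip}
Let $\Gamma$, $X$ and $\rho$ be as in Theorem~\ref{thm:super}. For every shear $\sigma$ there is $N\geq 1$ such that $\sigma^N\in\Gamma$ and $\rho(\sigma^N)$ is unipotent. In particular, $\rho(\sigma^N)$ belongs to a rational $\GG_a$-action on $X$.
\end{theorem}

Unipotent maps are defined in Section~\ref{sec:unip}. Since $\Gamma$ is finitely generated, it acts on a finitely generated field, so its elements have heights. A shear of large degree has a lacunary sequence of iterates of very small height. Word length gives no such bound for all iterates, because a finitely generated group has too few short words. We obtain it from the arithmetic Hodge index theorem (Proposition~\ref{prop:sparse}). A $p$-adic determinant then shows that the iterates depend rationally on time (Proposition~\ref{prop:dense}).

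Several of the tools have a history. The Hodge index theorem was applied to commuting automorphisms by Dinh and Sibony \cite{DS04}, and Lemma~\ref{lem:hodge} is a quantitative form of their proportionality argument. For recent bounds on the growth of degrees and heights, which we do not use, see \cite{HJ26,Hu26,HS26}. The $p$-adic interpolation of iterates is due to Bell \cite{Be06} and Poonen \cite{Po14}. Amerik \cite{Am11} combined it with Hrushovski's theorem, and it was applied to height gaps in \cite{BGS19}. The determinant argument follows the classical rationality criteria of Kronecker and Dwork.

\section{Preliminary results}

\subsection{Shears}
For $v\in\QQ^n$ let $v^\perp$ be the space of rational linear forms vanishing on $v$, and let $R_v\subseteq\QQ[x_1,\ldots,x_n]$ be the kernel of $\partial_v$. This ring is generated by $v^\perp$ and is the coordinate ring of the quotient $\AA^n/v$. For $P\in R_v$ we write $\sigma(P,v)$ for the shear $x\mapsto x+P(x)v$. Thus $\psi=\sigma(x_2^2,e_1)$.

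We say that $g\in\Gamma_n$ \emph{carries $v$ to $v'$} if $g(x+tv)=g(x)+tv'$ for all $x$ and $t$. In this case
\begin{equation}\label{eq:conj}
g\,\sigma(P,v)\,g^{-1}=\sigma(P\circ g^{-1},v').
\end{equation}
For a homomorphism $\rho$ defined on $\Gamma\subseteq\Gamma_n$ and for $g\in\Gamma_n$, we define $\rho^g$ on $g^{-1}\Gamma g$ by $\rho^g(\gamma):=\rho(g\gamma g^{-1})$.

\begin{lemma}\label{lem:subspace}
Let $\PPP\subseteq\QQ[x_2,\ldots,x_n]$ be a subspace which is stable under a subgroup of finite index in $\SL_{n-1}(\ZZ)\ltimes\ZZ^{n-1}$. If $\PPP$ contains a polynomial of degree $\delta$, then it contains all polynomials of degree $\leq\delta$.
\end{lemma}

\begin{proof}
Taking logarithms of unipotent elements, we see that $\PPP$ is stable under the operators $\partial_i$ and $x_i\partial_j$, $i\neq j$. By differentiation and induction it contains all polynomials of degree $<\delta$. The claim follows because the forms of degree $\delta$ are an irreducible $\mathfrak{sl}_{n-1}$-module.
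\end{proof}

The next lemma is an integral variant of Derksen's theorem on generators of the tame group, see \cite[\S5.2]{vdE00}.

\begin{lemma}\label{lem:powers}
Every shear has a positive power in $\Gamma_n$, and hence in any given subgroup of finite index.
\end{lemma}

\begin{proof}
By \eqref{eq:conj} we may take $v=e_1$. The polynomials $P$ such that $\sigma(P,e_1)$ has a positive power in $\Gamma_n$ form a subspace $\PPP$ as in Lemma~\ref{lem:subspace}, and $x_2^2\in\PPP$. The shear $\sigma(x_3^2,e_2)$ is conjugate to $\psi$ under $\SL_n(\ZZ)$ and carries $e_1$ to $e_1$. So $x_2^\delta\in\PPP$ implies $(x_2-x_3^2)^\delta\in\PPP$. Hence the degrees in $\PPP$ are unbounded, and Lemma~\ref{lem:subspace} concludes the proof.
\end{proof}

\subsection{Unipotent transformations}\label{sec:unip}
Let $K$ be a field of characteristic zero. We call $u\in\Aut(K)$ \emph{unipotent} if for every $f\in K$ there is $\Phi_f\in K(t)$, without poles in $\ZZ$, such that
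\[
\Phi_f(m)=u^mf\quad\text{for all } m\in\ZZ.
\]
For an arbitrary $u$, the elements $f$ with this property form a subfield, and $f\mapsto\Phi_f$ is a homomorphism on it. If $u$ is unipotent, then $(\log u)(f):=\Phi_f'(0)$ is a derivation of $K$. It is compatible with conjugation, and $\log u^m=m\log u$. Applying $u^m$ to the coefficients of $\Phi_f(t)$ gives $\Phi_f(t+m)$. So $\Phi_f'(m)=u^m\Phi'_f(0)$, and the kernel of $\log u$ is the fixed field of $u$.

\begin{lemma}\label{lem:log}
Let $u\in\Aut(K)$ be unipotent.
\begin{enumerate}
\item If $\tilde u$ is unipotent and commutes with $u$, then $u\tilde u$ is unipotent and $\log(u\tilde u)=\log u+\log\tilde u$.
\item If $\eta_0,\ldots,\eta_r$ are derivations with $u^m\eta_0u^{-m}=\sum_jm^j\eta_j$ for all $m\in\ZZ$, then $\eta_1=[\log u,\eta_0]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write the function $\tilde\Phi_f(t)$ belonging to $\tilde u$ as a reduced fraction, and replace each coefficient $c$ by $\Phi_c(s)$. The resulting function $G(s,t)$ is regular on $\ZZ^2$, and $G(m,m')=u^m\tilde u^{m'}f$. Now restrict to $s=t$ and differentiate at $0$.

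(2) Extend $\eta_j$ to $K(t)$ by $\eta_j(t)=0$. Then $\Phi_{\eta_0f}=\sum_jt^j\eta_j(\Phi_f)$, since both sides agree on $\ZZ$. Differentiating at $0$ gives the claim.
\end{proof}

For an irreducible variety $X$, we let $u\in\Bir(X)$ act on $\CC(X)$ by $uf:=f\circ u^{-1}$. If $u$ is unipotent, then $f\mapsto\Phi_f(-t)$ defines a rational map $\alpha\colon\AA^1\times X\dashrightarrow X$ which restricts to $u^m$ on $\{m\}\times X$. It is a rational $\GG_a$-action, because the group law holds on the dense set $\ZZ^2$. For affine varieties the next lemma is a special case of \cite{Kr18}.

\begin{lemma}\label{lem:regular}
If $X$ is normal and $u\in\Aut(X)$ is unipotent, then $\alpha$ is a morphism. In particular, $\log u$ is a regular vector field.
\end{lemma}

\begin{proof}
Fix $x\in X$ and an affine open set $U$ which contains $u^m(x)$ for infinitely many $m$. Let $0\neq f\in\OO(U)$, and suppose that $\AA^1\times\{x\}$ lies in a component $D$ of the polar divisor of $\alpha^*f$. For almost all $m$, the zero divisor of $\alpha^*f$ contains no component of $D_m:=D\cap(\{m\}\times X)$. By normality, $1/\alpha^*f$ is then regular and zero on a dense subset of $D_m$. So $f\circ u^m$ is not regular at $x$ for almost all $m$, contrary to the choice of $U$.

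Thus $\alpha^*f$ is regular at $(t,x)$ for almost all $t\in\CC$. Applying this to generators of $\OO(U)$, we get the same for $\alpha$. Since $\alpha(t+1,\cdot)=u\circ\alpha(t,\cdot)$, the domain of $\alpha$ is stable under $t\mapsto t\pm1$. Hence it contains $\AA^1\times\{x\}$.
\end{proof}

\subsection{Ingredients from Arakelov geometry}\label{sec:arakelov}
Let $E$ be a finitely generated field over $\QQ$ of transcendence degree $d\geq1$, and put $\nu:=d+1$. A \emph{model} is a normal integral scheme, projective and flat over $\ZZ$, with smooth generic fiber and function field $E$.

For $f_0,\ldots,f_r\in E$, not all zero, there is a model on which $(f_0:\cdots:f_r)$ is a morphism to $\PP^r_\ZZ$. Let $L(f_0,\ldots,f_r)$ be the pull-back of $\OO(1)$ with the Fubini--Study metric. This is a nef hermitian line bundle. For instance, $L(1,1)$ is the trivial bundle with $\|1\|=2^{-1/2}$. Let $\NNN$ be the set of formal linear combinations of these bundles with non-negative rational coefficients. Any $\nu$ elements of $\NNN$ live on a common model and have a real intersection number, which does not depend on the model. The group $\Aut(E)$ acts on $\NNN$ through its action on tuples, and it preserves intersection numbers.

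We use the following two facts.

\smallskip
\noindent\textbf{Positivity} \cite[\S3.2]{BGS94}. Let $N_1,\ldots,N_d\in\NNN$. Let $M$ be a hermitian line bundle on a common model, with a non-zero global section $s$ of sup norm $\leq1$. Then
\begin{equation}\label{eq:pos}
M\cdot N_1\cdots N_d\ \geq\ \sum_W\ord_W(s)\,(N_1\cdots N_d\mid W),
\end{equation}
where $W$ runs over the prime divisors. Each height $(N_1\cdots N_d\mid W)$ is non-negative. If $W$ lies over a prime $p$, it is $\log p$ times the geometric intersection number on $W$ over $\FF_p$. In particular, intersection numbers on $\NNN$ are non-negative.

\smallskip
\noindent\textbf{Hodge index theorem} \cite[Theorem~1.3]{YZ17}. Let $N_1,\ldots,N_{d-1}$ be nef hermitian line bundles which are big on the generic fiber. If $M$ is a hermitian line bundle such that the geometric intersection number of $M,N_1,\ldots,N_{d-1}$ on the generic fiber is zero, then $M^2\cdot N_1\cdots N_{d-1}\leq0$.

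\smallskip
Write $A\preceq B$ if $A\cdot N_1\cdots N_d\leq B\cdot N_1\cdots N_d$ for all $N_i\in\NNN$. Such inequalities can be applied factor by factor in a product of elements of $\NNN$. Fix generators $y_1,\ldots,y_r$ of the field $E$ and put
\[
H:=L(1,y_1,\ldots,y_r)+L(1,1).
\]
Then $H$ is big on the generic fiber, and $H^\nu\geq L(1,1)\cdot L(1,y_1,\ldots,y_r)^d>0$.

Every $A\in\NNN$ satisfies $A\preceq cH$ for some $c$. Indeed, a tuple $(f_0,\ldots,f_j)$ is proportional to a tuple of integral forms of some degree $e$ in $1,y_1,\ldots,y_r$. So $eL(1,y_1,\ldots,y_r)-L(f_0,\ldots,f_j)$ has a non-zero global section. Its norm becomes $\leq1$ after adding a multiple of $L(1,1)$, and \eqref{eq:pos} applies. For $g\in\Aut(E)$ we can therefore define
\[
h(g):=gH\cdot H^d,\qquad
|g|:=\min\{\lambda\geq1\mid gH\preceq\lambda H\text{ and }H\preceq\lambda\, gH\}.
\]
Note that $|g^{-1}|=|g|$ and $|g_1g_2|\leq|g_1|\,|g_2|$.

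Let $\NNN^+$ be the set of all $c\,gH+A$ with $c\in\QQ_{>0}$, $g\in\Aut(E)$ and $A\in\NNN$. Its elements are big on the generic fiber, and all intersection numbers on $\NNN^+$ are positive. Part (2) of the next lemma is a numerical version of Siu's inequality.

\begin{lemma}\label{lem:hodge}
Let $A,B,S,T\in\NNN^+$.
\begin{enumerate}
\item Put $\ip{x}{y}:=x\cdot y\cdot N_1\cdots N_{d-1}$ with $N_i\in\NNN^+$. Then
\[
\left|\frac{\ip AT}{\ip AS}-\frac{\ip BT}{\ip BS}\right|
\leq\frac{\ip ST}{\ip SS}\,\sqrt{\frac{2\ip AB\ip SS}{\ip AS\ip BS}}\,.
\]
\item We have $T\preceq 3^d\,\dfrac{T\cdot S^d}{S^\nu}\,S$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On the real span of $A,B,S,T$ the form is negative semi-definite on a hyperplane, by the Hodge index theorem. As $\ip SS>0$, it is negative semi-definite on the orthogonal complement of $S$. This complement contains
\[
x:=\frac{A}{\ip AS}-\frac B{\ip BS}\quad\text{and}\quad y:=T-\frac{\ip ST}{\ip SS}S .
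\]
We have
\[
-\ip xx\leq \frac{2\ip AB}{\ip AS\ip BS},\qquad -\ip yy\leq\frac{\ip ST^2}{\ip SS},\qquad \ip xy=\ip xT .
\]
The claim is now the Cauchy--Schwarz inequality.

(2) Taking $B=S$ in (1) gives $\ip AT/\ip AS\leq3\ip ST/\ip SS$. Thus in the quotient $(T\cdot A_1\cdots A_d)/(S\cdot A_1\cdots A_d)$ with $A_i\in\NNN^+$, we may replace the $A_i$ by $S$ one at a time, each time at the cost of a factor $3$. The case $A_i\in\NNN$ follows by continuity.
\end{proof}

\subsection{An invariant valuation}
We need the following case of Hrushovski's theorem, see \cite[Theorem~0.1]{Va18}. Let $Y$ be a geometrically irreducible variety over $\FF_q$, let $U\subseteq Y$ be open, and let $g\colon U\to Y$ be dominant. Then there is $y\in U(\overline{\FF}_q)$ such that $g(y)$ is the image of $y$ under a power of the $q$-Frobenius.

\begin{lemma}\label{lem:valuation}
Let $u\in\Aut(E)$. There are a prime $p$, a transcendence basis $t_1,\ldots,t_d$ of $E$ and a valuation $\ord\colon E^*\to\ZZ$ with the following properties.
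\begin{enumerate}
\item On $\QQ(t_1,\ldots,t_d)$ it is the $p$-adic Gauss valuation, with $\ord(p)=1$.
\item For every $\kappa\geq1$, some positive power $w$ of $u$ satisfies
\[
\ord(wf-f)\geq\ord(f)+\kappa\quad\text{for all } f\in E.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
After passing to a power, $u$ fixes the algebraic closure $E_0$ of $\QQ$ in $E$. For a suitable $N$, the field $E$ is the function field of a smooth scheme $Y$ over $\OO_{E_0}[1/N]$ with geometrically irreducible fibers, and $u$ is induced by an open immersion $g\colon U\to Y$, where $U\subseteq Y$ is open and meets every fiber. Apply Hrushovski's theorem to the fiber over a prime of $E_0$ which is unramified over a rational prime $p$. We get a closed point of $U$ which is fixed by $g$.

The local ring $(\OO,\mm)$ of this point is $u$-stable. It has a finite residue field and a regular system of parameters $p,z_1,\ldots,z_d$. Let $\ord$ be the $\mm$-adic order, and put $t_i:=z_i/p$. The residues of the $t_i$ are algebraically independent, which gives (1).

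Some power $w$ acts trivially on the finite ring $\OO/\mm^{\kappa+1}$. Then $(w-1)\mm^j\subseteq\mm^{j+\kappa}$ for all $j\geq0$. So $\ord(wf/f-1)\geq\kappa$ for all non-zero $f\in\OO$, and this property passes to quotients.
\end{proof}

\section{Proof of Theorem~\ref{thm:super} and Theorem~\ref{thm:unip}}

In the first two subsections we keep the notation of Section~\ref{sec:arakelov}.

\subsection{From a lacunary sequence to all iterates}

\begin{proposition}\label{prop:sparse}
Put $\varepsilon:=1/(8\nu^3)$, and let $u\in\Aut(E)$ satisfy the following conditions.
\begin{enumerate}
\item The sequence $|u^m|$ grows at most polynomially.
\item There are integers $1=b_0<b_1<\cdots$ with bounded quotients $b_{i+1}/b_i$ such that $|u^{b_i}|=O(b_i^\varepsilon)$.
\end{enumerate}
Then $h(u^M)=O(M^{1/2})$ as $M\to\infty$.
\end{proposition}

\begin{proof}
Let $M\geq2$. The letter $C$ denotes various positive constants which are independent of $M$, and $\asymp$ denotes equality up to such a factor. Put $H_m:=u^mH$.

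\smallskip
(a) \emph{An almost invariant class.} The function $V(N):=(\sum_{|m|\leq N}H_m)^\nu$ is positive and increasing, and it has polynomial growth by (1). Comparing its values at $M,2M,4M,\ldots$, we find $N$ with $M\leq N\leq M^2$ and $V(2N)\leq CV(N)$. Put
\[
S:=\frac1{2N+1}\sum_{|m|\leq N}H_m,\qquad S':=\frac1{2N+1}\sum_{|m|\leq 2N}H_m .
\]
Then $S'\cdot S^d\leq (S')^\nu\leq CS^\nu$, so $S'\preceq CS$ by Lemma~\ref{lem:hodge}(2). Since $u^{\pm m}S\preceq S'$ for $|m|\leq N$, we obtain
\begin{equation}\label{eq:almost}
C^{-1}S\preceq u^mS\preceq CS\quad\text{for }|m|\leq N.
\end{equation}
Put $a_j:=H^j\cdot S^{\nu-j}$ and $r_j:=a_j/a_{j-1}$. By \eqref{eq:almost},
\begin{equation}\label{eq:aj}
H_m^j\cdot S^{\nu-j}\asymp a_j\quad\text{for }|m|\leq N.
\end{equation}
Averaging the case $j=1$ over $m$ gives $r_1\asymp1$. Hence Lemma~\ref{lem:hodge}(2) yields
\begin{equation}\label{eq:dom}
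H_m\preceq CS\quad\text{for }|m|\leq N.
\end{equation}
In particular, $r_j\leq C$ for all $j$, and $h(u^M)\leq Ca_0$. Since $a_\nu=H^\nu$ is a constant, it remains to bound the $r_j$ from below.

\smallskip
(b) \emph{One step.} Fix $1\leq j\leq d$. For a product $\Pi$ of $j$ elements of $\NNN^+$ put
\[
\varphi(\Pi):=\frac{\Pi\cdot H\cdot S^{d-j}}{\Pi\cdot S^{\nu-j}} .
\]
Let $A=H_m$ and $B=H_{m'}$, where $|m|,|m'|\leq N$ and $|m-m'|$ is one of the $b_i$. By (2) we have $A\preceq DB$ and $B\preceq DA$ with $D:=CN^\varepsilon\geq1$. For $0\leq l<j$ consider the form
\[
\ip xy:=x\cdot y\cdot A^l\cdot B^{j-1-l}\cdot S^{d-j}.
\]
From \eqref{eq:aj} and \eqref{eq:dom} we get
\begin{gather*}
\ip AB\leq CD^ja_{j+1},\qquad \ip SS\leq CD^ja_{j-1},\qquad \ip SH\leq C\ip SS,\\
\ip AS,\ \ip BS\geq C^{-1}D^{-j}a_j .
\end{gather*}
So Lemma~\ref{lem:hodge}(1) with $T=H$ gives
\[
\left|\varphi(A^{l+1}B^{j-1-l})-\varphi(A^lB^{j-l})\right|\leq CD^{2j}\sqrt{r_{j+1}/r_j}.
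\]
Summing over $l$, we get a bound of the same form for $|\varphi(A^j)-\varphi(B^j)|$.

\smallskip
(c) \emph{Averaging.} Let $|m|\leq N$. The greedy algorithm writes $|m|$ as a sum of at most $C\log N$ of the numbers $b_i$. We have $\varphi(H^j)=r_{j+1}$ and $D^{2j}\log N\leq CN^{2\nu\varepsilon}$. So (b) gives
\[
\varphi(H_m^j)\leq r_{j+1}+CN^{2\nu\varepsilon}\sqrt{r_{j+1}/r_j}.
\]
On the other hand, applying $u^{-m}$ and using \eqref{eq:almost}, we find
\[
\varphi(H_m^j)\asymp \frac{H^j\cdot H_{-m}\cdot S^{d-j}}{a_j}.
\]
The average of the right-hand side over $|m|\leq N$ is $1$. Therefore
\[
C^{-1}\leq r_{j+1}+CN^{2\nu\varepsilon}\sqrt{r_{j+1}/r_j}.
\]
Since $r_j\leq C$, this implies $r_{j+1}\geq C^{-1}N^{-4\nu\varepsilon}r_j$, whichever of the two summands is larger. Starting from $r_1\asymp1$, we conclude that
\[
h(u^M)\leq Ca_0=\frac{Ca_\nu}{r_1\cdots r_\nu}\leq CN^{2\nu^3\varepsilon}=CN^{1/4}\leq CM^{1/2}.\qedhere
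\]
\end{proof}

\subsection{A criterion for unipotence}

\begin{proposition}\label{prop:dense}
Let $u\in\Aut(E)$. If $h(u^m)=o(m)$ as $m\to\infty$, then a positive power of $u$ is unipotent.
\end{proposition}

\begin{proof}
Take $p$, $t_i$ and $\ord$ from Lemma~\ref{lem:valuation}, and put $T:=L(1,t_1,\ldots,t_d)$. On any model where $(1:t_1:\cdots:t_d)$ is a morphism, this morphism is finite over the generic point of $\PP^d_{\FF_p}$. As models are normal, $\ord=\ord_W$ for a prime divisor $W$ which dominates $\PP^d_{\FF_p}$. Hence $(T^d\mid W)\geq\log p$. Put $c:=16\,L(1,1)\cdot T^d$. Choose $\kappa\geq2$ with $\kappa\log p>c$, and let $w$ be the corresponding power of $u$.

Let $f\in E$ with $\ord(f)\geq0$, and put $f_m:=w^mf$. For $r\geq 1$ let $\Delta_r$ be the determinant of the $2r\times 2r$ matrix with rows
\[
\textstyle\left(\binom m0,\ldots,\binom m{r-1},\ \binom m0f_m,\ldots,\binom m{r-1}f_m\right),\qquad 0\leq m<2r.
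\]
Replacing the rows by their successive finite differences at $m=0$, we get
\[
\Delta_r=\det\Big(\tbinom ij\,(w-1)^{i-j}w^jf\Big)_{r\leq i<2r,\ 0\leq j<r}.
\]
The entry with indices $i,j$ has order at least $\kappa(i-j)$. So $\ord(\Delta_r)\geq\kappa r^2$.

By its definition, $\Delta_r$ is an integral polynomial in $f_0,\ldots,f_{2r-1}$, of degree $\leq1$ in each variable. The absolute values of its coefficients add up to at most $(2r)!\,2^{4r^2}\leq2^{8r^2}$. Thus it defines a global section of sup norm $\leq1$ of
\[
16r^2L(1,1)+\sum_{0\leq m<2r}L(1,f_m).
\]
Since $\ord(f_m)\geq0$, this section vanishes to order $\ord(\Delta_r)$ along $W$. Both $L(1,f)$ and $T$ are dominated by multiples of $H$, so $L(1,f_m)\cdot T^d=O(h(w^m))=o(m)$. If $\Delta_r\neq0$, then \eqref{eq:pos} gives
\[
\kappa r^2\log p\leq cr^2+o(r^2).
\]
Hence $\Delta_r=0$ for all large $r$.

For such $r$ there are $A_r,B_r\in E[t]$ of degree $<r$, not both zero, with $B_r(m)f_m=A_r(m)$ for $0\leq m<2r$. Necessarily $B_r\neq0$. The polynomial $A_rB_{r+1}-A_{r+1}B_r$ has degree $<2r$ and has $2r$ zeros, so $A_r/B_r$ does not depend on $r$. Write it as a reduced fraction $A/B$. Then $B(m)f_m=A(m)$ for infinitely many $m$.

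Since $\kappa\geq2$, the series $\sum_j\binom tj(w-1)^jf$ converges in the Tate algebra over the completion of $E$, and its value at $m\in\ZZ$ is $f_m$. By Strassmann's theorem, a non-zero element of this algebra has only finitely many zeros in the unit disc. Hence $B(m)f_m=A(m)$ for all $m\in\ZZ$, and $B(m)\neq0$ because $A$ and $B$ are coprime. The elements $f$ with $\ord(f)\geq0$ generate $E$, so $w$ is unipotent.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:unip}}
We may assume $\dim X\geq1$. Put $K:=\CC(X)$, and let $\Gamma$ act on $K$ through $\rho$. Choose a finite set $y$ of generators of $K$ over $\CC$, and a finite symmetric generating set of $\Gamma$. The formulas for the action of these generators on $y$ involve finitely many complex numbers. Together with $y$, these numbers generate a $\Gamma$-stable subfield $E\subseteq K$ which is finitely generated over $\QQ$. An element of $\Gamma$ which is unipotent on $E$ is unipotent on $K$, because $E$ and $\CC$ generate $K$. We use $|\cdot|$ and $\varepsilon$ for this field $E$.

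Choose $a\in\Gamma$ which fixes all coordinates except $x_2,x_3$, and acts on these by a matrix in $\SL_2(\ZZ)$ with eigenvalues $\lambda^{\pm1}$, $\lambda>1$. Let $\ell_+,\ell_-$ be Galois conjugate eigenforms in $x_2,x_3$. Let $\delta\geq1$ be any integer with $\lambda^{\delta\varepsilon}\geq|a|^4$. By Lemma~\ref{lem:powers} there is a non-zero multiple $P\in\QQ[x_2,x_3]$ of $\ell_+^\delta+\ell_-^\delta$ with $u:=\sigma(P,e_1)\in\Gamma$.

Put $b_0:=1$, and $b_i:=\lambda^{\delta i}+\lambda^{-\delta i}\in\ZZ$ for $i\geq1$. Then $P\circ a^{-i}+P\circ a^i=b_iP$ for $i\geq 1$, so
\[
u^{b_i}=(a^iua^{-i})(a^{-i}ua^i),\qquad |u^{b_i}|\leq|u|^2|a|^{4i}\leq|u|^2\,b_i^{\varepsilon}.
\]
Every $m\geq2$ can be written as $\sum_{i=0}^Ic_ib_i$ with bounded integers $c_i\geq0$ and $I=O(\log m)$. Then
\[
u^m=u^{c_0}\prod_{i=1}^I(a^iu^{c_i}a^{-i})\prod_{i=1}^I(a^{-i}u^{c_i}a^{i}).
\]
After cancellation this is a word of length $O(\log m)$ in $a$ and $u$, so $|u^m|$ grows at most polynomially. By Propositions~\ref{prop:sparse} and~\ref{prop:dense}, a power of $u$ is unipotent.

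Let $\PPP$ be the set of all $P\in R_{e_1}$ for which the theorem holds for $\sigma(P,e_1)$. It is a subspace by Lemma~\ref{lem:log}(1). By \eqref{eq:conj} it is stable under $\Gamma\cap(\SL_{n-1}(\ZZ)\ltimes\ZZ^{n-1})$. We have just seen that it contains polynomials of every large degree, so $\PPP=R_{e_1}$ by Lemma~\ref{lem:subspace}. For the other directions $v$, apply this to $\rho^g$ with $g\in\SL_n(\ZZ)$.
\qed

\subsection{The support of an action}
Let $\Gamma$, $X$, $\rho$ and $K=\CC(X)$ be as before, and fix an algebraic closure $\overline K$. By Theorem~\ref{thm:unip} we can define
\[
\theta(P,v):=\tfrac1N\log\rho\big(\sigma(P,v)^N\big)\in\Der_\CC K
\]
for sufficiently divisible $N$. By Lemma~\ref{lem:log}(1) this is $\QQ$-linear in $P\in R_v$. For fixed $P$ it is also $\QQ$-linear on the space of all $v$ with $\partial_vP=0$. If $\gamma\in\Gamma$ carries $v$ to $v'$, then \eqref{eq:conj} gives
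\begin{equation}\label{eq:equiv}
\gamma\,\theta(P,v)\,\gamma^{-1}=\theta(P\circ\gamma^{-1},v').
\end{equation}
Let $P\in R_v$ and $Q\in R_v\cap R_w$. Applying \eqref{eq:equiv} and Lemma~\ref{lem:log}(2) to the powers of $\sigma(NQ,w)$, we get
\begin{equation}\label{eq:bracket}
[\theta(Q,w),\theta(P,v)]=-\theta(Q\,\partial_wP,v).
\end{equation}
For $v\neq0$ we extend $\theta(\cdot,v)$ to a $\overline K$-linear map
\[
\theta_v\colon\overline K\otimes_\QQ R_v\to\overline K\otimes_K\Der_\CC K.
\]

\begin{lemma}\label{lem:ideal}
The kernel of $\theta_v$ contains an ideal of finite codimension.
\end{lemma}

\begin{proof}
Let $0\neq\ell\in v^\perp$. Since $n\geq3$, there is $w\notin\QQ v$ with $\ell(w)=0$. Then $\partial_w\colon R_v\to R_v$ is surjective. Let $z_1,\ldots,z_r$ be a transcendence basis of $K$ over $\CC$. For derivations $\xi,\eta$ we have
\[
[\xi,\eta](z_j)=\sum_i\Big(\xi(z_i)\frac{\partial\,\eta(z_j)}{\partial z_i}-\eta(z_i)\frac{\partial\,\xi(z_j)}{\partial z_i}\Big).
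\]
So $[\xi,\eta]$ depends $K$-linearly on the vector $J(\xi):=(\xi(z_i),\partial\xi(z_j)/\partial z_i)\in K^{r+r^2}$. Choose a non-trivial relation $\sum_mc_mJ(\theta(\ell^m,w))=0$ with $c_m\in K$. By \eqref{eq:bracket}, $\theta_v$ vanishes on the ideal generated by $\sum_mc_m\ell^m$. Now let $\ell$ run through a basis of $v^\perp$.
\end{proof}

By the Chinese remainder theorem there is a unique finite set $\Sigma_v\subset(\AA^n/v)(\overline K)$ such that $\theta_v=\sum_{p\in\Sigma_v}\theta_{v,p}$, where each $\theta_{v,p}$ is non-zero and vanishes on a power of the maximal ideal of $p$. In particular, for $\ell\in v^\perp$ the sequence $(\theta(\ell^m,v))_{m\geq0}$ is linearly recurrent over $K$. Let $\Sigma(\ell,v)\subset\overline K$ be the set of roots of its minimal polynomial.

\begin{proposition}\label{prop:support}
There is a unique finite set $\Sigma\subset\AA^n(\overline K)$ such that $\ell(\Sigma)=\Sigma(\ell,v)$ for all non-zero rational $\ell$ and $v$ with $\ell(v)=0$. It is stable under the Galois group of $K$, and its image in $\AA^n/v$ is $\Sigma_v$.
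\end{proposition}

\begin{proof}
(a) We have
\[
\sum_{m\geq0}\theta(\ell^m,v)\frac{t^m}{m!}=\sum_{p\in\Sigma_v}e^{t\ell(p)}\,G_p(t\ell),
\qquad G_p(\ell):=\theta_{v,p}\big(e^{\ell-\ell(p)}\big).
\]
Each $G_p$ is a polynomial map on $v^\perp$. It is non-zero, since the powers of the functions $\ell-\ell(p)$ span $\overline K\otimes R_v$. The set $\Sigma(\ell,v)$ consists of the $c$ such that $e^{ct}$ occurs in this exponential polynomial. Hence $\Sigma(\ell,v)\subseteq\ell(\Sigma_v)$, and $\#\Sigma(\ell,v)=\#\Sigma_v$ for all $\ell$ outside a proper Zariski closed subset of $v^\perp$.

By \eqref{eq:equiv}, the number $\#\Sigma(\ell,v)$ is constant on the orbits of $\Lambda:=\Gamma\cap\SL_n(\ZZ)$ on pairs $(\ell,v)$. Since $n-1\geq2$, the orbit of any $\ell\neq0$ under the stabilizer of $v$ in $\Lambda$ is Zariski dense in $v^\perp$. Therefore
\begin{equation}\label{eq:bij}
\ell\colon\Sigma_v\to\Sigma(\ell,v)\ \text{ is a bijection for every }0\neq\ell\in v^\perp.
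\end{equation}

(b) Fix $\ell\neq0$. The series above is linear in $v\in\ker\ell$. So the union $\Sigma(\ell)$ of all the sets $\Sigma(\ell,v)$ is finite, and it equals $\Sigma(\ell,v)$ for general $v$. The orbit of any $v\neq0$ under the stabilizer of $\ell$ in $\Lambda$ is Zariski dense in $\ker\ell$. Comparing cardinalities, we get $\Sigma(\ell,v)=\Sigma(\ell)$ for all non-zero $v\in\ker\ell$. Any two linear forms vanish on a common $v\neq0$, so by \eqref{eq:bij} the number $k:=\#\Sigma(\ell)$ does not depend on $\ell$. If $k=0$, take $\Sigma=\varnothing$. Otherwise put $\Sigma(0):=\{0\}$.

\smallskip
(c) Fix $\ell_0\neq0$ and write $\Sigma(\ell_0)=\{c_1,\ldots,c_k\}$. For each $\ell$ choose $v\neq0$ with $\ell(v)=\ell_0(v)=0$, depending only on $\ell$ modulo $\QQ\ell_0$. Let $\phi_i(\ell)$ be the value of $\ell$ at the point of $\Sigma_v$ where $\ell_0$ equals $c_i$. Then
\[
\Sigma(\ell)=\{\phi_1(\ell),\ldots,\phi_k(\ell)\},\qquad \phi_i(\ell+s\ell_0)=\phi_i(\ell)+sc_i\quad(s\in\QQ).
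\]
We claim that $\phi_i$ is additive. Fix $i$, $\ell$ and $\ell'$. For $s,t\in\QQ$ choose $v\neq0$ on which both $\ell+s\ell_0$ and $\ell'+t\ell_0$ vanish. Choose $p\in\Sigma_v$ at which the first form takes the value $\phi_i(\ell)+sc_i$. Evaluating the second form and the sum of the two at $p$, we find indices $j,l$ with
\[
\phi_i(\ell)+sc_i+\phi_j(\ell')+tc_j=\phi_l(\ell+\ell')+(s+t)c_l .
\]
Since $\QQ^2$ is not a finite union of lines, one of these $k^2$ equations holds identically in $s$ and $t$. For this equation $c_i=c_l=c_j$, so $i=j=l$, and the claim follows.

Thus $\phi_i$ is the evaluation at a point $p_i\in\AA^n(\overline K)$, and we put $\Sigma:=\{p_1,\ldots,p_k\}$. The remaining assertions hold because a finite set is determined by its images under all rational linear forms.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:super}}
The two cases exclude each other. If $\Sigma$ is empty, then all $\theta(P,v)$ vanish, and (1) holds. So let $k:=\#\Sigma\geq1$. Then $\Sigma$ is a $K$-point of $\Sym^k\AA^n$, that is, a rational map $\pi=\pi_\rho\colon X\dashrightarrow\Sym^k\AA^n$.

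\smallskip
(a) \emph{Equivariance.} Write $\Sigma_\rho$ for $\Sigma$. The elements $g\in\Gamma_n$ which satisfy
\begin{equation}\label{eq:twist}
g(\Sigma_{\rho^g})=\Sigma_\rho\quad\text{for all $\Gamma$ and all $\rho$}
\end{equation}
form a subgroup, because $(\rho^g)^{g'}=\rho^{gg'}$. If $g$ carries $v$ to $v'$, then the derivation attached to $(P,v)$ by $\rho^g$ is $\theta(P\circ g^{-1},v')$. Hence $g(\Sigma_{\rho^g})$ and $\Sigma_\rho$ have the same image in $\AA^n/v'$. For affine $g$ this applies to every $v'\neq0$. For $g=\psi$ it applies to every non-zero $v'\in\QQ e_1+\QQ e_3$. Two finite sets with the same projections along infinitely many directions are equal. So \eqref{eq:twist} holds for all $g\in\Gamma_n$.

For $g\in\Gamma$, the homomorphism $\rho^g$ is the conjugate of $\rho$ by $\rho(g)$. So $\pi_{\rho^g}=\pi\circ\rho(g)^{-1}$ by transport of structure. Now \eqref{eq:twist} reads $g\circ\pi=\pi\circ\rho(g)$.

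\smallskip
(b) \emph{Dominance.} The closure $Y$ of the image of $\pi$ is $\Gamma$-stable and contains a cycle of $k$ distinct points. By Lemma~\ref{lem:powers} and Zariski density, $Y$ is stable under $x\mapsto x+tP(x)v$ for all $t\in\CC$ and all shears $\sigma(P,v)$. The group generated by these maps contains all complex shears along the coordinate axes, so it is transitive on $k$-tuples of distinct points. Hence $Y=\Sym^k\AA^n$. As $\Gamma$ acts faithfully on $Y$, the homomorphism $\rho$ is injective.

\smallskip
(c) \emph{Regularity.} Let $X$ be normal and $\rho(\Gamma)\subseteq\Aut(X)$. We argue as in Fatou's lemma on recurrent sequences. Let $\OO$ be a local ring of $X$. By Lemma~\ref{lem:regular}, the sequence $(\theta(\ell^m,v))_m$ lies in the finite $\OO$-module $\Der_\CC\OO$. Let $\mu$ be its minimal polynomial. The $\OO$-module generated by its shifts embeds in $(\Der_\CC\OO)^{\deg\mu}$ by taking initial terms, so it is finite. Hence the shift operator satisfies a monic polynomial over $\OO$, and $\mu$ divides this polynomial.

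Thus the coordinates of the points of $\Sigma$ are integral over $\OO$. The components of $\pi$ are polynomials in these coordinates and lie in $K$. By normality they lie in $\OO$, and so $\pi$ is a morphism.
\qed

\section{Proof of the Main Theorem}

\subsection{Splitting off an affine space}

\begin{proposition}\label{prop:split}
Let $X$ be irreducible and let $\rho\colon\Gamma\to\Bir(X)$ be injective. Let $\beta\colon X\dashrightarrow\AA^n$ be the composition of $\pi$ with the barycenter map $\Sym^k\AA^n\to\AA^n$. Then there is a birational map $X\dashrightarrow\AA^n\times Z$ with first component $\beta$, where
\[
\CC(Z)=F:=\{f\in K\mid\theta(1,v)f=0\text{ for all }v\in\QQ^n\}.
\]
If $X$ is normal and $\rho(\Gamma)\subseteq\Aut(X)$, this map can be chosen to be an isomorphism.
\end{proposition}

\begin{proof}
For suitable $N$, the translations by $Ne_1,\ldots,Ne_n$ lie in $\Gamma$ and act unipotently. So the action of the lattice $N\ZZ^n$ extends to a rational action of $\GG_a^n$. By Weil's regularization theorem \cite{We55}, this action is regular on a variety $X'$ birational to $X$. The identity $\beta(b\cdot x)=\beta(x)+b$ holds for $b\in N\ZZ^n$, hence for all $b\in\GG_a^n$. So the domain of $\beta$ is stable, and after shrinking $X'$ we may assume that $\beta$ is a morphism. In the normal regular case we can take $X'=X$, by Lemma~\ref{lem:regular} and Theorem~\ref{thm:super}.

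Put $Z:=\beta^{-1}(0)$. Then $\AA^n\times Z\to X'$, $(b,z)\mapsto b\cdot z$, is an isomorphism with inverse $x\mapsto(\beta(x),(-\beta(x))\cdot x)$. The field $\CC(Z)$ consists of the $\GG_a^n$-invariants, so it equals $F$.
\end{proof}

\begin{corollary}\label{cor:small}
If $\rho\colon\Gamma\to\Bir(X)$ is injective and $\dim X\leq2n-2$, then $\rho$ is birationally conjugate to the product of the standard action on $\AA^n$ and an action on $Z$ in which all shears have finite order.
\end{corollary}

The bound is sharp, as the projectivized tangent bundle of $\AA^n$ shows.

\begin{proof}
Since $kn\leq\dim X$, we have $k=1$. So $\beta=\pi$ is equivariant. By \eqref{eq:equiv}, the group $\Gamma\cap\SL_n(\ZZ)$ preserves $F$. As $\dim Z\leq n-2$, no subgroup of finite index in $\SL_n(\ZZ)$ embeds in $\Bir(Z)$, by the theorem of \cite{CX18} quoted in the introduction. By Margulis' normal subgroup theorem, a subgroup $\Lambda$ of finite index acts trivially on $F$.

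We show by induction on $\delta=\deg P$ that $\theta(P,v)$ vanishes on $F$. The case $\delta=0$ is the definition of $F$. Let $\delta\geq1$. By the induction hypothesis and \eqref{eq:bracket} with $Q=1$, the derivation $\theta(P,v)$ preserves $F$. By \eqref{eq:equiv}, $\theta(P\circ\gamma^{-1}-P,v)$ then vanishes on $F$ for all $\gamma\in\Lambda$ fixing $v$. Modulo lower terms, these differences span the forms of degree $\delta$ in $R_v$, because these forms are a non-trivial irreducible representation of $\SL_{n-1}$. This completes the induction. So every shear has a power which acts trivially on $F$.

It remains to show that $F=F_\rho$ is $\Gamma$-stable. Let $g\in\Gamma_n$ be affine or equal to $\psi^{\pm1}$. For sufficiently divisible $N$, the map $g\,\sigma(N,v)\,g^{-1}$ is the product of a translation and a linear shear, both acting trivially on $F$. Hence $F_\rho\subseteq F_{\rho^g}$. This holds for all $\rho$, so it extends to all $g\in\Gamma_n$. For $g\in\Gamma$ we have $F_{\rho^g}=gF$, and therefore $gF=F$.
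\end{proof}

\subsection{Proof of the Main Theorem}
The group $\Gamma$ acts faithfully on $\AA^n\times Z$ through the first factor. The converse implications in (1) and (2) are contained in Proposition~\ref{prop:split}.

For (3), assume first that $X$ is irreducible and normal. Since $\pi$ is dominant and $\dim X\leq n$, we have $k=1$, and $Z$ is a point. So $\pi=\beta\colon X\to\AA^n$ is an equivariant isomorphism.

In general, a subgroup $\Gamma'\subseteq\Gamma$ of finite index stabilizes every irreducible component of $X$. A non-trivial translation in $\Gamma'$ has infinite order on some component $X_1$. By Theorem~\ref{thm:super}, the group $\Gamma'$ acts faithfully on the normalization $\widetilde X_1$. By the first case, $\widetilde X_1\simeq\AA^n$ with the standard action.

The preimage in $\widetilde X_1$ of the singular locus of $X$ is a proper closed subset which is stable under a lattice of translations. It is therefore empty. Thus $X_1$ is smooth and meets no other component. Since $X$ is connected, $X=X_1$, and the first case applies to $\Gamma$ itself.
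\qed

\end{document}
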